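\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Stochastic heat equations with continuous coefficients]{Non-uniqueness and uniqueness in law for stochastic heat equations with non-degenerate continuous coefficients}
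\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 35R60, 35R11, 42B25}
\keywords{stochastic heat equation, uniqueness in law, Stroock--Varadhan theorem, Littlewood--Paley decomposition, convex order}

\begin{abstract}
We study whether the Stroock--Varadhan uniqueness theorem extends to the equation $u_t=-(-\Delta)^{\alpha/2}u+\sigma(u)\dot W$ in one space dimension, where $\alpha\in(1,2]$ and $\dot W$ is space-time white noise. In general it does not. For each $\gamma<1/\alpha$, we construct a scalar functional $\sigma$, uniformly close to $1$ and $\gamma$-H\"older continuous in the $L_2$ norm, for which two solutions starting from zero have different laws. The construction turns the square-sum mechanism of Dong, Jung, and Kim for non-local operators into a cascade of Littlewood--Paley blocks. We then prove that no such example exists for pointwise coefficients $\sigma(u(t,x))$ on the line when $\alpha=2$. In that case uniqueness in law holds for every uniformly continuous $\sigma$ that is bounded below by a positive constant, with no H\"older condition. It also holds for every uniformly continuous monotone $\sigma\ge0$. In particular, nonnegative solutions of $u_t=u_{xx}+u^\gamma\dot W$ are unique in law for all $\gamma\in(0,1]$.
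\end{abstract}

\maketitle

\section{Introduction}

We study the stochastic heat equation
\begin{equation}\label{eq:she}
u_t=-(-\Delta)^{\alpha/2}u+\sigma(u)\dot W\quad\text{in }(0,\infty)\times D,\qquad u(0,\cdot)=u_0,
\end{equation}
where $D$ is the line or the circle, $\alpha\in(1,2]$, and $\dot W$ is space-time white noise. Two kinds of coefficients occur in the literature. A \emph{functional} coefficient depends on the whole profile $u(t,\cdot)$, as is usual for equations in Hilbert spaces. A \emph{pointwise} coefficient has the form $\sigma(u(t,x))$, as in models of branching and interacting populations. For both kinds we address the following question:
\begin{quote}
\itshape
If $\sigma$ is uniformly continuous and bounded away from zero, does \eqref{eq:she} determine the law of $u$?
\end{quote}
For stochastic differential equations in $\R^d$ the answer is yes, by the theorem of Stroock and Varadhan \cite{SV79}. Its proof rests on $L_p$-estimates, which are not available in infinite dimensions. For functional coefficients, uniqueness in law was obtained under H\"older conditions combined with trace or summability conditions in \cite{ABGP06,Zam00}. Bass and Perkins \cite{BP12} treated \eqref{eq:she} with $\alpha=2$ on an interval, for H\"older exponents above $1/2$ and under additional smoothness and decay assumptions. Han \cite{Han22} used generalized couplings to treat non-degenerate coefficients with H\"older exponents above $3/4$.

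For pointwise coefficients and $\alpha=2$, Mytnik and Perkins \cite{MP11} proved pathwise uniqueness for H\"older exponents above $3/4$. Mueller, Mytnik, and Perkins \cite{MMP14} showed that uniqueness in law fails for $\sigma(z)=|z|^\gamma$ with $\gamma<3/4$. Their example depends on the zero of $\sigma$, and it leaves the question above open; see the discussion in \cite{BP12}. For nonnegative solutions with $\sigma(z)=z^\gamma$, uniqueness in law is classical when $\gamma=1/2$ or $\gamma=1$, and Mytnik \cite{Myt98} proved it for $\gamma\in(1/2,1)$ by duality. That method does not reach $\gamma<1/2$; see also \cite{BMP10}.

We answer the question for both kinds of coefficients. For functional coefficients the answer is no, even if $\sigma$ is scalar, close to $1$, and H\"older continuous of any prescribed order below $1/\alpha$ (Theorem~\ref{thm:non}). For pointwise coefficients on the line with $\alpha=2$ the answer is yes (Theorem~\ref{thm:uni}). The same proof covers monotone coefficients, and hence $\sigma(z)=z^\gamma$ for $\gamma<1/2$ (Corollary~\ref{cor:power}). To our knowledge these results are new, although we cannot exclude overlap with very recent preprints.

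The counterexample is based on an idea from the work of Dong, Jung, and Kim \cite{DJK26} on non-local operators with square-Dini coefficients. There, each Littlewood--Paley piece is estimated using only the size of the coefficient, and small perturbations of the coefficient accumulate through the sum of their squares. When this sum is large, a block of high frequencies interacts with itself and returns a signal at low frequency. They show this by adapting a construction of C.~Liu. In our setting, the $k$-th block of the solution has $2^k$ modes. Raising $\sigma^2$ by $s$ perturbs each of them by a relative amount $s$, so the square sum is $2^ks^2$. The key estimate, Lemma~\ref{lem:block}, says that the normalized energy $\cE_k$ of the block satisfies
\[
\cE_k(u(t,\cdot))=\text{a time average of }\sigma^2+O(2^{-\beta k})\qquad\text{for every }\beta<1/2,
\]
whatever the regularity of $\sigma$. Thus the block detects the perturbation as soon as the square sum grows like a positive power of $2^k$. We let each block raise the coefficient by enough to be detected by the next coarser block. This cascade may or may not be set off from infinite frequency at time zero. Passing information down from infinity in this way is an idea of Bramson and Kalikow \cite{BK93} in the theory of $g$-measures.

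The uniqueness theorem needs a different argument. Cox, Fleischmann, and Greven \cite{CFG96} found that interacting diffusions preserve functions all of whose second derivatives are nonnegative, so that expectations of such functions increase with the noise coefficient. Joseph, Khoshnevisan, and Mueller \cite{JKM17} used lattice approximations to transfer this comparison to \eqref{eq:she} with Lipschitz coefficients. We extend it to arbitrary weak solutions whose coefficients are separated by a small margin. We then create the margin by a symmetry of the equation: a parabolic dilation multiplies $\sigma$ by a constant, and adding a constant to $u$ translates $\sigma$.

Section~\ref{sec:main} contains the notation and the precise statements, and Section~\ref{sec:aux} collects three preliminary lemmas. The counterexample is constructed in Section~\ref{sec:non}. Uniqueness is proved in Section~\ref{sec:uni}.

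\medskip
\noindent\textbf{AI usage statement.} This paper was written by an AI system and has not been refereed.

\section{Notation and main results}\label{sec:main}

Let $D=\R$ or $D=\T=\R/\Z$. In both cases we regard $(0,1)$ as a subset of $D$. We write $P_t=e^{-t(-\Delta)^{\alpha/2}}$ and denote its kernel by $G_t$. The inner product of $L_2(D)$ is $\langle\cdot,\cdot\rangle$, and $\|X\|_q=(\E|X|^q)^{1/q}$ for a random variable $X$. The letter $N$ stands for constants that may change from one occurrence to the next. They never depend on the scale parameters $k$ and $h$ used below.

For a functional coefficient $\sigma:L_2(0,1)\to\R$, we set $\sigma(u)(s,y)=\sigma(u(s,\cdot)|_{(0,1)})$. For a pointwise coefficient $\sigma:\R\to\R$, we set $\sigma(u)(s,y)=\sigma(u(s,y))$. Initial data are deterministic, bounded, and uniformly continuous. A \emph{solution} of \eqref{eq:she} consists of a filtered probability space satisfying the usual conditions, a white noise $W$ with respect to its filtration, and an adapted continuous random field $u$ such that
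\begin{equation}\label{eq:mild}
u(t,x)=P_tu_0(x)+\int_0^t\int_DG_{t-s}(x-y)\,\sigma(u)(s,y)\,W(ds,dy)
\end{equation}
almost surely for each $(t,x)$, and
\begin{equation}\label{eq:mom}
\sup_{t\le T,\,x\in D}\|u(t,x)\|_q<\infty\qquad\text{for all }T<\infty,\ q\in[2,\infty).
\end{equation}
The law of a solution is its distribution on $C([0,\infty)\times D)$.

\begin{remark}\label{rem:class}
Condition \eqref{eq:mom} is automatic if $\sigma$ is bounded. For $\alpha=2$, $D=\R$, and a continuous pointwise coefficient of linear growth, solutions are usually taken with paths in the space of functions of subexponential growth, where they exist; see \cite{MP11,Shi94}. Such solutions also satisfy \eqref{eq:mom}. Indeed, the usual stopping and Gronwall argument bounds $e^{-\lambda|x|}\|u(t,x)\|_q$ uniformly in $\lambda\in(0,1]$, and we may let $\lambda\to0$.
\end{remark}

We begin with the negative result.

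\begin{theorem}\label{thm:non}
Let $D=\R$ or $D=\T$, $\alpha\in(1,2]$, $\gamma\in(0,1/\alpha)$, and $\varepsilon>0$. There are a functional $\sigma:L_2(0,1)\to[1,1+\varepsilon]$ and a constant $N$ such that
\[
|\sigma(v)-\sigma(v')|\le N\|v-v'\|_{L_2(0,1)}^\gamma\qquad\text{for all }v,v'\in L_2(0,1),
\]
and \eqref{eq:she} with $u_0=0$ has two solutions $u^+$ and $u^-$ for which $u^+(1,\cdot)$ and $u^-(1,\cdot)$ have different laws.
\end{theorem}

\begin{remark}\label{rem:gap}
For $D=\T$, this is an equation in the Hilbert space $L_2(\T)$ whose diffusion coefficient is a multiple of the identity. Since $\alpha$ may be taken close to $1$, no H\"older exponent below $1$ guarantees uniqueness in law for all non-degenerate equations of this type. For a fixed $\alpha$, however, we do not determine the optimal exponent. When $\alpha=2$, the range $1/2\le\gamma\le3/4$ is not decided here.
\end{remark}

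For pointwise coefficients we make the following assumption.

\begin{assumption}\label{ass}
The function $\sigma:\R\to[0,\infty)$ is uniformly continuous, and at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\inf_\R\sigma>0$;
\item $\sigma$ is monotone.
\end{enumerate}
\end{assumption}

Such a function has at most linear growth. It need not be bounded.

\begin{theorem}\label{thm:uni}
Let $D=\R$ and $\alpha=2$, and let $\sigma$ be a pointwise coefficient satisfying Assumption~\ref{ass}. Then any two solutions of \eqref{eq:she} with the same initial data have the same law.
\end{theorem}

Taking $\sigma(z)=\max\{z,0\}^\gamma$, we obtain the following consequence.

\begin{corollary}\label{cor:power}
Let $\gamma\in(0,1]$ and $u_0\ge0$. Any two nonnegative solutions of $u_t=u_{xx}+u^\gamma\dot W$ on $\R$ with initial data $u_0$ have the same law.
\end{corollary}

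\begin{remark}
By the example in \cite{MMP14}, uniform continuity alone is not enough in Theorem~\ref{thm:uni}. Our proof in case (i) uses dilations of the line, and we make no claim for bounded domains.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

\subsection{Stochastic convolutions}
The next lemma is a standard consequence of the Burkholder--Davis--Gundy and Minkowski inequalities and Plancherel's identity; see \cite{Wal86}.

\begin{lemma}\label{lem:conv}
Let $q\ge2$, and let $\theta$ be a predictable field with $\|\theta(s,y)\|_q\le K$ on $[0,T]\times D$.
\begin{enumerate}[label=(\roman*)]
\item For deterministic $g$, we have $\|\int_0^T\int_Dg\,\theta\,W(ds,dy)\|_q\le N(q)K\|g\|_{L_2((0,T)\times D)}$.
\item The field $v(t,x)=\int_0^t\int_DG_{t-s}(x-y)\theta(s,y)W(ds,dy)$ satisfies, for $t,t'\le T$,
\[
\|v(t,x)-v(t',x')\|_q\le N(q,\alpha,T)K\big(|t-t'|^{(\alpha-1)/(2\alpha)}+|x-x'|^{(\alpha-1)/2}\big).
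\]
\end{enumerate}
\end{lemma}

\subsection{Littlewood--Paley blocks}
We use the Haar system. Let $\psi=1_{[0,1/2)}-1_{[1/2,1)}$, and set $\psi_{k,m}=2^{k/2}\psi(2^k\cdot-m)$ for $k\ge1$ and $0\le m<2^k$. By translation invariance,
\[
\kappa_k(s)=\|P_s\psi_{k,m}\|_{L_2(D)}^2
\]
does not depend on $m$. It is nonincreasing in $s$, and $\kappa_k(0)=1$. We put $c_k=\int_0^\infty\kappa_k\,ds$ and $w_k=\kappa_k/c_k$, so that $w_k$ is a probability density on $(0,\infty)$.

\begin{lemma}\label{lem:haar}
With $N=N(\alpha)$, the following hold for all $k\ge1$ and $r,s>0$.
\begin{enumerate}[label=(\roman*)]
\item $N^{-1}2^{-\alpha k}\le c_k\le N2^{-\alpha k}$ and $\int_r^\infty w_k\,ds\le N(2^{\alpha k}r)^{-1/2}$.
\item For real numbers $b_m$,
\[
\Big\|P_s\sum_mb_m\psi_{k,m}\Big\|_{L_2(D)}^2\le N(1+2^{\alpha k}s)^{-1}\sum_mb_m^2.
\]
\item $\int_0^\infty\|(P_{s+r}-P_s)\psi_{k,m}\|_{L_2(D)}^2\,ds\le r$.
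\end{enumerate}
\end{lemma}

\begin{proof}
We use Plancherel's identity, with frequencies $\xi\in\R$ if $D=\R$ and $\xi\in2\pi\Z$ if $D=\T$. We have
\[
|\hat\psi_{k,m}(\xi)|^2\le N2^{-k}\min\{2^{-k}|\xi|,2^k/|\xi|\}^2.
\]

(i) The first bound in the minimum gives $\kappa_k(s)\le N(2^{\alpha k}s)^{-3/\alpha}$. Since $\kappa_k\le1$, this gives the upper bound for $c_k$. The second bound shows that, for a large absolute constant $R$, at most half of the squared norm of $\psi_{k,m}$ comes from $|\xi|>2^kR$. Hence $\kappa_k(s)\ge\frac12e^{-2R^\alpha}$ for $s\le2^{-\alpha k}$, which gives the lower bound for $c_k$. The tail estimate now follows from $3/\alpha-1\ge1/2$ when $2^{\alpha k}r\ge1$, and it is trivial otherwise.

(ii) Let $g=\sum_mb_m\psi_{k,m}$. The primitives of the $\psi_{k,m}$ have disjoint supports, so $g=f'$ with $\|f\|_{L_2}\le2^{-k}\|g\|_{L_2}$. Since $\|P_sf'\|_{L_2}\le Ns^{-1/\alpha}\|f\|_{L_2}$, we get
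\[
\|P_sg\|_{L_2}^2\le\min\{1,N(2^{\alpha k}s)^{-2/\alpha}\}\|g\|_{L_2}^2.
\]
Now use $2/\alpha\ge1$.

(iii) Integration in $s$ produces the multiplier $(1-e^{-r|\xi|^\alpha})^2/(2|\xi|^\alpha)$, which is at most $r$.
\end{proof}

\subsection{Directionally convex functions}
Let $\cC(\R^d)$ be the set of smooth functions $f$ such that all derivatives of positive order are bounded and $D_{ij}f\ge0$ for all $i,j$. The following lemma goes back to \cite{CFG96}; for the one-dimensional case, see also \cite{EJS98}.

\begin{lemma}\label{lem:dcx}
Let $f\in\cC(\R^d)$.
\begin{enumerate}[label=(\roman*)]
\item If $A:\R^{d'}\to\R^d$ is a matrix with nonnegative entries, then $f\circ A\in\cC(\R^{d'})$.
\item Let $b:\R\to\R$ be smooth with bounded derivatives of every positive order, and let $Z^a$ solve $dZ=b(Z)\,dB$, $Z_0=a$. Then $f_t(z)=\E f(Z_t^{z_1},z_2,\dots,z_d)$ belongs to $\cC(\R^d)$.
\end{enumerate}
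\end{lemma}

\begin{proof}
Part (i) is the chain rule. For (ii), the derivatives of $Z_t^a$ in $a$ have moments bounded uniformly in $a$; see \cite{Kun90}. Hence $f_t$ is smooth and its derivatives of positive order are bounded. Clearly $D_{ij}f_t\ge0$ for $i,j\ge2$. The derivative $\partial_aZ_t^a$ is the exponential martingale of $\int b'(Z^a)\,dB$. By Girsanov's theorem,
\[
D_1f_t(z)=\E D_1f(\tilde Z_t^{z_1},z_2,\dots,z_d),\qquad d\tilde Z=(bb')(\tilde Z)\,dt+b(\tilde Z)\,dB.
\]
The last equation is scalar, and its coefficients are locally Lipschitz with linear growth. Thus $\tilde Z_t^a$ is nondecreasing in $a$. Since $D_1f$ is nondecreasing in every variable, so is $D_1f_t$.
\end{proof}

\section{Non-uniqueness for functional coefficients}\label{sec:non}

This section contains the proof of Theorem~\ref{thm:non}. For $v\in L_2(0,1)$, the normalized energy of the $k$-th block is
\[
\cE_k(v)=\frac1{2^kc_k}\sum_{0\le m<2^k}\langle v,\psi_{k,m}\rangle^2.
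\]

\subsection{The energy of one block}
The next estimate uses only the size of the coefficient.

\begin{lemma}\label{lem:block}
Let $\theta=\theta(s)$ be a predictable process with $|\theta|\le2$, and let $u$ be the continuous version of $\int_0^t\int_DG_{t-s}(x-y)\theta(s)W(ds,dy)$. Define $R_k$ by
\begin{equation}\label{eq:block}
\cE_k(u(t,\cdot))=\int_0^tw_k(t-s)\,\theta(s)^2\,ds+R_k(t).
\end{equation}
Then for every $\beta\in(0,1/2)$,
\[
\E\sup_{t\le1}|R_k(t)|\le N(\alpha,\beta)\,2^{-\beta k}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a fixed time.} Fix $t\le1$ and $q\ge2$. For $s\le t$, let
\[
M_m(s)=\int_0^s\int_DP_{t-r}\psi_{k,m}(y)\,\theta(r)\,W(dr,dy).
\]
By the stochastic Fubini theorem, $M_m(t)=\langle u(t,\cdot),\psi_{k,m}\rangle$. By Lemmas~\ref{lem:conv} (i) and \ref{lem:haar} (i),
\begin{equation}\label{eq:Mm}
\|M_m(s)\|_q\le N2^{-\alpha k/2}.
\end{equation}
The quadratic variation of $M_m$ at time $t$ is $\int_0^t\kappa_k(t-s)\theta(s)^2\,ds$. Applying It\^o's formula to $M_m^2$ and summing over $m$, we find
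\[
R_k(t)=\frac2{2^kc_k}\int_0^t\int_DP_{t-s}\Big[\sum_mM_m(s)\psi_{k,m}\Big](y)\,\theta(s)\,W(ds,dy).
\]
The Burkholder--Davis--Gundy inequality, Lemma~\ref{lem:haar} (ii), and \eqref{eq:Mm} give
\begin{equation}\label{eq:Rfix}
\begin{aligned}
\|R_k(t)\|_q^2&\le N2^{2(\alpha-1)k}\int_0^t\frac{\sum_m\|M_m(s)\|_q^2}{1+2^{\alpha k}(t-s)}\,ds\\
&\le N2^{2(\alpha-1)k}\cdot2^{(1-\alpha)k}\cdot k2^{-\alpha k}=Nk2^{-k}.
\end{aligned}
\end{equation}

\emph{Step 2: increments.} Let $t,t'\le1$. By Lemmas~\ref{lem:conv} (i) and \ref{lem:haar} (iii),
\[
\|\langle u(t,\cdot)-u(t',\cdot),\psi_{k,m}\rangle\|_{2q}\le N|t-t'|^{1/2}.
\]
Together with \eqref{eq:Mm} for the exponent $2q$, this yields
\[
\|\cE_k(u(t,\cdot))-\cE_k(u(t',\cdot))\|_q\le N2^{\alpha k/2}|t-t'|^{1/2}.
\]
Since $w_k$ is nonincreasing, the integral in \eqref{eq:block} is Lipschitz in $t$ with constant $8w_k(0)\le N2^{\alpha k}$. Therefore $\|R_k(t)-R_k(t')\|_q\le N4^k|t-t'|^{1/2}$.

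\emph{Step 3: the supremum.} Choose $\vartheta\in(0,1)$ so small that $(1-\vartheta)/2-2\vartheta>\beta$. Interpolating between \eqref{eq:Rfix} and Step 2, we obtain
\[
\|R_k(t)-R_k(t')\|_q\le N(k2^{-k})^{(1-\vartheta)/2}4^{k\vartheta}|t-t'|^{\vartheta/2}\le N2^{-\beta k}|t-t'|^{\vartheta/2}.
\]
Since $R_k$ is continuous and $R_k(0)=0$, Kolmogorov's continuity theorem with $q>2/\vartheta$ finishes the proof.
\end{proof}

\subsection{The coefficient}
Set
\[
\beta=\frac{\gamma(\alpha-1)}{2(1-\gamma)},\qquad s_k=2^{-\beta k},\qquad\eta_k=\frac{s_{k+1}}8.
\]
The condition $\gamma<1/\alpha$ is equivalent to $\beta<1/2$, that is, to the exponential growth of the square sums $2^ks_k^2$. By Lemma~\ref{lem:haar} (i), there are numbers $r_k=N2^{-(\alpha-2\beta)k}$ such that
\begin{equation}\label{eq:rk}
\int_{r_k}^\infty w_k\,ds\le\eta_k.
\end{equation}
They are summable because $2\beta<1<\alpha$. By Lemma~\ref{lem:block} with an exponent $\beta'\in(\beta,1/2)$,
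\[
\bP\Big(\sup_{t\le1}|R_k(t)|>\eta_k\Big)\le N2^{-(\beta'-\beta)k},
\]
where $N$ does not depend on $\theta$. We can therefore fix $k_0\ge1$ such that $s_{k_0}\le\varepsilon$, $\sum_{k\ge k_0}r_k\le1$, and, for every $\theta$ as in Lemma~\ref{lem:block},
\begin{equation}\label{eq:good}
\bP\Big(\sup_{t\le1}|R_k(t)|\le\eta_k\text{ for all }k\ge k_0\Big)\ge\frac34.
\end{equation}

Let $\chi(z)=\min\{\max\{z-2,0\},1\}$, and define
\[
\varphi_k(v)=\chi\Big(\frac{\cE_k(v)-1}{\eta_k}\Big),\qquad a(v)=1+\sup_{k\ge k_0}s_k\varphi_k(v),\qquad\sigma=\sqrt a.
\]
Thus $\varphi_k=0$ where $\cE_k\le1+2\eta_k$, and $\varphi_k=1$ where $\cE_k\ge1+3\eta_k$. For $n\ge k_0$, we also define
\[
a_n^-=1+\max_{k_0\le k\le n}s_k\varphi_k,\qquad a_n^+=\max\{a_n^-,1+s_{n+1}\},\qquad\sigma_n^\pm=\sqrt{a_n^\pm}.
\]
All these coefficients take values in $[1,1+s_{k_0}]$, and $|\sigma-\sigma_n^\pm|\le s_{n+1}$.

\begin{lemma}\label{lem:coef}
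The functionals $\sigma$ and $\sigma_n^\pm$ are $\gamma$-H\"older continuous on $L_2(0,1)$, with a constant independent of $n$. Each $\sigma_n^\pm$ is Lipschitz continuous.
\end{lemma}

\begin{proof}
By Bessel's inequality and Lemma~\ref{lem:haar} (i), $\sqrt{\cE_k}$ is Lipschitz with constant $N2^{(\alpha-1)k/2}$. The function $z\mapsto\chi((z^2-1)/\eta_k)$ is Lipschitz with constant $4/\eta_k$, and $s_k/\eta_k\le16$. With $r=\|v-v'\|_{L_2(0,1)}$, it follows that
\[
s_k|\varphi_k(v)-\varphi_k(v')|\le\min\{s_k,N2^{(\alpha-1)k/2}r\}\le Ns_k^{1-\gamma}2^{\gamma(\alpha-1)k/2}r^\gamma=Nr^\gamma,
\]
where the last equality is the definition of $\beta$. These bounds pass to suprema, and to square roots of functions bounded below by $1$.
\end{proof}

\subsection{The cascade}
By Lemma~\ref{lem:coef} and Picard iteration, \eqref{eq:she} with coefficient $\sigma_n^\pm$ and $u_0=0$ has a solution $u_n^\pm$. Lemma~\ref{lem:block} applies to it with $\theta(s)=\sigma_n^\pm(u_n^\pm(s,\cdot))$.

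\begin{lemma}\label{lem:cascade}
For every $n\ge k_0$,
\[
\bP\big(\cE_{k_0}(u_n^-(1,\cdot))\le1+\eta_{k_0}\big)\ge\frac34,\qquad
\bP\big(\cE_{k_0}(u_n^+(1,\cdot))\ge1+5\eta_{k_0}\big)\ge\frac34.
\]
\end{lemma}

\begin{proof}
For each of the two solutions, we argue on the corresponding event in \eqref{eq:good}.

\emph{The solution $u_n^-$.} Suppose that there is a first time $t\le1$ at which $\cE_k(u_n^-(t,\cdot))\ge1+2\eta_k$ for some $k\in[k_0,n]$. Before that time $\theta=1$, so \eqref{eq:block} gives $\cE_k(u_n^-(t,\cdot))\le1+\eta_k$. This is a contradiction. Hence $\theta=1$ on $[0,1]$, and the first assertion follows from \eqref{eq:block}.

\emph{The solution $u_n^+$.} Let $t_{n+1}=0$ and $t_k=t_{k+1}+r_k$ for $k_0\le k\le n$, so that $t_{k_0}\le1$. We show by downward induction on $k$ that
\begin{equation}\label{eq:ind}
\theta(t)^2\ge1+s_k\qquad\text{for all }t\in[t_k,1].
\end{equation}
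For $k=n+1$, this holds by the definition of $a_n^+$. Suppose that it holds for $k+1$, and let $t\in[t_k,1]$. Then $\theta^2\ge1+8\eta_k$ on $[t-r_k,t]$. By \eqref{eq:block} and \eqref{eq:rk},
\[
\cE_k(u_n^+(t,\cdot))\ge(1+8\eta_k)(1-\eta_k)-\eta_k\ge1+5\eta_k,
\]
where we used $8\eta_k\le1$. Thus $\varphi_k(u_n^+(t,\cdot))=1$, which proves \eqref{eq:ind}. The last display with $k=k_0$ and $t=1$ is the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:non}}
Fix one of the two signs, and identify $W$ with its Brownian sheet. By Lemma~\ref{lem:conv} (ii) and Kolmogorov's criterion, the pairs $(u_n^\pm,W)$ are tight for locally uniform convergence. Let $(u^\pm,W)$ be a limit in law along a subsequence. The independence of the future increments of $W$ from the past of the pair is preserved in the limit. Hence $W$ is a white noise for the augmented filtration generated by $(u^\pm,W)$.

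To verify \eqref{eq:mild}, fix $(t,x)$. In the equation for $u_n^\pm$, replace the process $s\mapsto\sigma_n^\pm(u_n^\pm(s,\cdot))$ by its values at the left endpoints of a partition of $[0,t]$. By Lemmas~\ref{lem:conv} and \ref{lem:coef}, the resulting error tends to zero in $L_2(\Omega)$ with the mesh, uniformly in $n$. The same holds for the limit. For a fixed partition, the stochastic integral is a finite sum of terms $\sigma_n^\pm(u_n^\pm(s_j,\cdot))$ multiplied by Wiener integrals of deterministic functions. This sum converges in law, jointly with $u_n^\pm(t,x)$, because $\sigma_n^\pm\to\sigma$ uniformly and $\sigma$ is continuous. Therefore $u^\pm$ satisfies \eqref{eq:mild} with coefficient $\sigma$. Condition \eqref{eq:mom} holds since $\sigma$ is bounded.

The two conditions in Lemma~\ref{lem:cascade} define disjoint closed sets of profiles. By the portmanteau theorem, $u^-(1,\cdot)$ lies in the first with probability at least $3/4$, and $u^+(1,\cdot)$ lies in the second with probability at least $3/4$. Their laws are therefore different. \qed

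\section{Uniqueness for pointwise coefficients}\label{sec:uni}

From now on, $D=\R$, $\alpha=2$, and all coefficients are pointwise, nonnegative, and uniformly continuous. Fix $T>0$, nonnegative functions $\phi_1,\dots,\phi_n\in C_0^\infty((0,T)\times\R)$, and $\Psi\in\cC(\R^n)$. We write
\[
\phi=(\phi_1,\dots,\phi_n),\qquad\bar\phi=\sum_j\phi_j,\qquad K=\max_j\sup|D_j\Psi|,\qquad\Lambda u=\int_0^T\int_\R\phi\,u\,dx\,dt\in\R^n.
\]
Theorem~\ref{thm:uni} will follow from the next comparison result.

\begin{proposition}\label{prop:comp}
Let $u$ and $\tilde u$ be solutions with coefficients $\sigma$ and $\tilde\sigma$ and initial data $u_0$ and $\tilde u_0$. Suppose that there are $\delta>0$ and a smooth function $\rho$, with bounded derivatives of every positive order, such that
\begin{equation}\label{eq:margin}
\sigma(z')\le\rho(z)\le\tilde\sigma(z')\qquad\text{whenever }|z-z'|\le\delta.
\end{equation}
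Then
\[
\E\Psi(\Lambda u)\le\E\Psi(\Lambda\tilde u)+K\int_0^T\int_\R\bar\phi\,P_t|u_0-\tilde u_0|\,dx\,dt.
\]
\end{proposition}

The point is that the right-hand side does not involve $\delta$ or $\rho$. In the proof, both are fixed, and the constants $N$ may depend on all the data of the proposition.

\subsection{A lattice scheme}
Let $L$ be a large integer, and set
\[
\tau=T/L,\qquad h=2\sqrt\tau,\qquad t_l=l\tau,\qquad I_i=[ih,(i+1)h).
\]
For $z\in\R^\Z$, let $(pz)_i=(z_{i-1}+2z_i+z_{i+1})/4$, and denote the convolution kernel of $p^m$ by $p^m(j)$. The local limit theorem \cite[Chapter VII]{Pet75} gives
\begin{equation}\label{eq:llt}
\sup_j|p^m(j)-hG_{m\tau}(jh)|\le N/m,\qquad m\ge1.
\end{equation}
In particular, $p^m(j)\le N(m+1)^{-1/2}$ for $m\ge0$. For a bounded uniformly continuous $f$, let $f^h=(f(ih))_{i\in\Z}$. Then
\begin{equation}\label{eq:det}
\sup_{l\le L,\,i\in\Z}|(p^lf^h)_i-P_{t_l}f(ih)|\to0\qquad\text{as }h\to0.
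\end{equation}
Indeed, if $f$ has four bounded derivatives, each step has error $O(h^4)$ by Taylor's formula. The general case follows by uniform approximation.

We consider right-continuous processes with states $(z,g)\in\R^\Z\times\R^n$. At each time $t_l$, $1\le l\le L$, the state is obtained from its left limit by the linear map
\[
A_l(z,g)=\Big(pz,\ g+h\tau\sum_i\phi(t_l,ih)z_i\Big),
\]
whose entries are nonnegative. Between these times, $g$ is constant. In the \emph{reference scheme}, the first component moves between these times according to
\[
dZ_i=h^{-1/2}\rho(Z_i)\,dB_i,
\]
where the $B_i$ are independent Brownian motions. Let $V(t,z,g)$ be the expectation of $\Psi$ of the second component at time $T$, when the reference scheme starts from $(z,g)$ at time $t$. Thus
\begin{equation}\label{eq:jump}
V(T,z,g)=\Psi(g),\qquad V(t_l-,z,g)=V(t_l,A_l(z,g)).
\end{equation}
Since $\phi$ has compact support and $p$ has range one, there is $J\le Nh^{-2}$ such that $V$ and the second components of the maps $A_l$ depend only on $g$ and on the $z_i$ with $|i|\le J$.

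\begin{lemma}\label{lem:V}
\begin{enumerate}[label=(\roman*)]
\item For each $t$, the function $V(t,\cdot)$ belongs to $\cC(\R^{2J+1+n})$. On each interval $[t_{l-1},t_l)$, $V$ is a $C^{1,2}$ solution of
\[
V_t+\frac1{2h}\sum_i\rho(z_i)^2D_{z_iz_i}V=0.
\]
\item For bounded sequences $z$ and $\tilde z$,
\[
|V(0,z,0)-V(0,\tilde z,0)|\le Kh\tau\sum_{l=1}^L\sum_i\bar\phi(t_l,ih)\,(p^{l-1}|z-\tilde z|)_i.
\]
\item $|V(t,z,g)|\le N(1+|g|+\max_{|i|\le J}|z_i|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Between two jump times the coordinates move independently. Hence the transition operator is a composition of finitely many operators of the form in Lemma~\ref{lem:dcx} (ii). Backward induction, using \eqref{eq:jump} and Lemma~\ref{lem:dcx}, gives $V(t,\cdot)\in\cC$. The equation is the backward Kolmogorov equation for a finite system with smooth coefficients; see \cite{Kun90}.

(ii) Run the scheme from $z$, $\tilde z$, $\min\{z,\tilde z\}$, and $\max\{z,\tilde z\}$ with the same Brownian motions. Both $p$ and the scalar diffusions preserve order, and the diffusions preserve means. The first two processes $Z$ and $\tilde Z$ therefore stay between the last two, and
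\[
\E|Z_i(t_l-)-\tilde Z_i(t_l-)|\le(p^{l-1}|z-\tilde z|)_i.
\]
The assertion follows from the definitions of $A_l$ and $K$.

(iii) We may assume that $z_i=0$ for $|i|>J$. Start the scheme at time $t$, and let $\mu(s)=\sup_i\E Z_i(s)^2$, which is bounded on $[t,T]$ for fixed $h$. If $(r,s]$ contains $m$ jump times, then $s-r\le(m+1)\tau$, so that
\[
h^{-1}\sum_jp^m(j)^2\le Nh^{-1}(m+1)^{-1/2}\le N(s-r)^{-1/2}.
\]
By Duhamel's formula and the linear growth of $\rho$,
\[
\mu(s)\le2\max_iz_i^2+N\int_t^s(s-r)^{-1/2}(1+\mu(r))\,dr.
\]
Gronwall's lemma gives $\mu\le N(1+\max_iz_i^2)$. Since $\Psi$ is Lipschitz, (iii) follows.
\end{proof}

\subsection{Discretization of a given solution}
Let $u$ be a solution with coefficient $\sigma$ and noise $W$. We define a process $(Y,\Gamma)$ that starts from $(u_0^h,0)$, jumps by $A_l$ at time $t_l$, and between these times satisfies $d\Gamma=0$ and
\begin{equation}\label{eq:Y}
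dY_i(t)=h^{-1}\int_{I_i}\sigma(u(t,y))\,W(dt,dy).
\end{equation}
The integrand is evaluated at $u$ rather than at $Y$. For this reason, $Y$ can be compared with $u$ without any regularity of $\sigma$. Let
\[
e(t)=\max_{|i|\le J}\sup_{x\in I_i}|Y_i(t)-u(t,x)|,\qquad Y^*=\sup_{t<T}\max_{|i|\le J}|Y_i(t)|.
\]

\begin{lemma}\label{lem:approx}
As $h\to0$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\bP(\sup_{t<T}e(t)>\delta)=O(h^r)$ for every $r>0$.
\item $\Gamma(T)\to\Lambda u$ in $L_1(\Omega)$.
\item $\|Y^*\|_2\le Nh^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:mom}, the field $\sigma(u)$ has bounded moments of all orders on $[0,T]\times\R$. Let $q>8$ and $v=u-P_tu_0$. Duhamel's formula gives
\[
Y_i(t_l)=(p^lu_0^h)_i+v_{l,i},\qquad v_{l,i}=\int_0^{t_l}\int_\R G^h(s,y)\,\sigma(u(s,y))\,W(ds,dy),
\]
where $G^h(s,y)=h^{-1}p^m(i-j)$ for $s\in[t_{l-m},t_{l-m+1})$ and $y\in I_j$.

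Let $H(s,y)=G^h(s,y)-G_{t_l-s}(ih-y)$. If $m\ge2$, then \eqref{eq:llt} and the bounds for the first derivatives of the heat kernel give $|H|\le N/(hm)$. Also, $\int|H|\,dy\le2$. The time interval with $m=1$ contributes at most $N(\tau/h+\sqrt\tau)\le Nh$ to $\iint H^2$. Hence
\[
\int_0^{t_l}\int_\R H^2\,dy\,ds\le Nh+N\sum_{m=2}^L\frac\tau{hm}\le Nh^{1/2}.
\]
By Lemma~\ref{lem:conv} (i), $\|v_{l,i}-v(t_l,ih)\|_q\le Nh^{1/4}$.

Next, consider the cell $[t_l,t_{l+1})\times I_i$. By \eqref{eq:Y} and the Burkholder--Davis--Gundy inequality, the oscillation of $Y_i$ on $[t_l,t_{l+1})$ has $L_q(\Omega)$ norm at most $N(\tau/h)^{1/2}\le Nh^{1/2}$. The same bound holds for the oscillation of $v$ on the cell. This follows from Lemma~\ref{lem:conv} (ii) and Kolmogorov's theorem, after rescaling the cell to the unit square. The deterministic parts of $Y$ and $u$ are uniformly close on all cells, by \eqref{eq:det} and the uniform continuity of $P_tu_0(x)$.

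There are at most $Nh^{-4}$ cells with $|i|\le J$. Consequently,
\[
\sup_{t<T}e(t)\le o(1)+e',\qquad\E(e')^q\le Nh^{q/4-4},
\]
where the term $o(1)$ is deterministic. Since $q$ is arbitrary, (i) follows. The same estimate shows that $\sup_{t<T}e(t)\to0$ in $L_2(\Omega)$. Thus $\Gamma(T)$ differs from a Riemann sum for $\Lambda u$ by a term that tends to zero in $L_1(\Omega)$. These Riemann sums converge in $L_1(\Omega)$ by Lemma~\ref{lem:conv} (ii), which proves (ii). Finally, the supremum of $|Y_i|$ on each cell is bounded in $L_2(\Omega)$, and summing the squares over the cells gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Let $\zeta$ be the infimum of the times $t<T$ with $e(t)>\delta$, and let $\zeta=T$ if there is no such time. This is a stopping time. By \eqref{eq:jump}, the process $U(t)=V(t,Y(t),\Gamma(t))$ is continuous. The intervals $I_i$ are disjoint, so the martingales in \eqref{eq:Y} are mutually orthogonal. By It\^o's formula and Lemma~\ref{lem:V} (i), the drift of $U$ is
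\begin{equation}\label{eq:drift}
\frac1{2h}\sum_{|i|\le J}\Big(\frac1h\int_{I_i}\sigma(u(t,y))^2\,dy-\rho(Y_i(t))^2\Big)D_{z_iz_i}V(t,Y(t),\Gamma(t)).
\end{equation}
The remaining part of $U$ is a true martingale, since the first derivatives of $V$ in $z$ are bounded. For $t<\zeta$, the differences in \eqref{eq:drift} are nonpositive by \eqref{eq:margin}, while $D_{z_iz_i}V\ge0$. Therefore
\[
\E U(\zeta)\le V(0,u_0^h,0).
\]
On $\{\zeta=T\}$, we have $U(\zeta)=\Psi(\Gamma(T))$. Since $|\Gamma|\le NY^*$, Lemmas~\ref{lem:V} (iii) and \ref{lem:approx} give
\[
\E|U(\zeta)-\Psi(\Gamma(T))|\le N(1+\|Y^*\|_2)\,\bP(\zeta<T)^{1/2}\to0.
\]
Together with Lemma~\ref{lem:approx} (ii), this shows that
\[
\E\Psi(\Lambda u)\le V(0,u_0^h,0)+o(1).
\]

We repeat the argument for $\tilde u$, with the same function $V$. By \eqref{eq:margin}, the differences in \eqref{eq:drift} are now nonnegative before the stopping time. Hence
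\[
V(0,\tilde u_0^h,0)\le\E\Psi(\Lambda\tilde u)+o(1).
\]
Finally, by Lemma~\ref{lem:V} (ii) and \eqref{eq:det} with $f=|u_0-\tilde u_0|$,
\[
\limsup_{h\to0}|V(0,u_0^h,0)-V(0,\tilde u_0^h,0)|\le K\int_0^T\int_\R\bar\phi\,P_t|u_0-\tilde u_0|\,dx\,dt.
\]
Combining the last three displays proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uni}}
Let $u$ and $v$ be two solutions with initial data $u_0$. In case (ii) of Assumption~\ref{ass}, we may assume that $\sigma$ is nondecreasing, after replacing $u$ and $v$ by $-u$ and $-v$ if necessary.

\emph{Step 1: rescaling one solution.} Let $\varepsilon\in(0,1)$ and $\lambda=(1+\varepsilon)^2$. Put $b=0$ in case (i) and $b=\varepsilon$ in case (ii), and define
\[
\tilde u(t,x)=v(\lambda^2t,\lambda x)-b.
\]
Under the change of variables $(s,y)=(\lambda^2s',\lambda y')$ in \eqref{eq:mild}, the heat kernel acquires the factor $\lambda^{-1}$ and the white noise acquires the factor $\lambda^{3/2}$. Hence $\tilde u$ is a solution, for the rescaled noise and filtration, with
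\[
\tilde\sigma(z)=(1+\varepsilon)\,\sigma(z+b),\qquad\tilde u_0(x)=u_0(\lambda x)-b.
\]

\emph{Step 2: the margin.} Let $\sigma_\delta$ be the convolution of $\sigma$ with a smooth probability density supported in $[-\delta,\delta]$. Since $\sigma$ is uniformly continuous, all derivatives of $\sigma_\delta$ of positive order are bounded.

In case (i), choose $\delta$ so small that $|\sigma(z)-\sigma(z')|\le\frac\varepsilon3\inf\sigma$ whenever $|z-z'|\le2\delta$. Then $|\sigma_\delta(z)-\sigma(z')|\le\frac\varepsilon3\sigma(z')$ for $|z-z'|\le\delta$. Since
\[
1\le\Big(1+\frac\varepsilon2\Big)\Big(1-\frac\varepsilon3\Big),\qquad\Big(1+\frac\varepsilon2\Big)\Big(1+\frac\varepsilon3\Big)\le1+\varepsilon,
\]
the function $\rho=(1+\varepsilon/2)\sigma_\delta$ satisfies \eqref{eq:margin}.

In case (ii), take $\delta=\varepsilon/4$ and $\rho(z)=\sigma_\delta(z+\varepsilon/2)$. If $|z-z'|\le\delta$, then $\rho(z)$ is an average of values of $\sigma$ on $[z',z'+\varepsilon]$. Thus \eqref{eq:margin} follows from monotonicity.

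\emph{Step 3: conclusion.} We apply Proposition~\ref{prop:comp} and let $\varepsilon\to0$. The integral of $\bar\phi\,P_t|u_0-\tilde u_0|$ tends to zero by dominated convergence. Moreover, $\Lambda\tilde u\to\Lambda v$ in $L_1(\Omega)$, by the continuity of $v$ and \eqref{eq:mom}. Hence $\E\Psi(\Lambda u)\le\E\Psi(\Lambda v)$. Exchanging $u$ and $v$, we obtain
\[
\E\Psi(\Lambda u)=\E\Psi(\Lambda v)\qquad\text{for all }\Psi\in\cC(\R^n).
\]

The function $\Psi_0(g)=(1+(g_1+\dots+g_n)^2)^{1/2}$ belongs to $\cC(\R^n)$, and all its second derivatives are strictly positive. For any $f\in C_0^\infty(\R^n)$, we therefore have $f+N\Psi_0\in\cC(\R^n)$ when $N$ is large. It follows that $\E f(\Lambda u)=\E f(\Lambda v)$, so $\Lambda u$ and $\Lambda v$ have the same law. Here $T$, $n$, and the nonnegative functions $\phi_j$ are arbitrary, and integrals against such functions generate the Borel $\sigma$-algebra of $C([0,\infty)\times\R)$. Thus $u$ and $v$ have the same law. \qed

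\end{document}
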